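\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}

\def\pdim{\mathrm{pdim}}
\def\idim{\mathrm{idim}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\newcommand{\eps}{\varepsilon}

\title{On the Prague dimension of clique factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Prague dimension of a graph is the least number of complete graphs needed to embed it as an induced subgraph of their direct product.
In 1980, Lov\'asz, Ne\v{s}et\v{r}il and Pultr asked for the Prague dimension of the union of $r$ disjoint cliques of size $s$.
Alon and Alweiss answered this question for fixed $s$ and left open the case in which $r$ and $s$ grow together.
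We show that the answer is $(1+o(1))\max\{s,\log_2 r\}$ unless $\log r=s^{1+o(1)}$, and that it is $s^{1+o(1)}$ in this remaining range.
It follows that the optimal ratio in the prophet inequality for the intersection of $q$ matroids is $q^{1-o(1)}$, which improves the lower bound $q^{1/2+o(1)}$ of Saxena, Velusamy and Weinberg.

Our colourings are algebraic. For large $r$, they come from lattice points on a sphere.
For small $r$, we label the cliques by differential equations over a finite field, and exploit that such an equation determines the next Taylor coefficient of a solution from the previous ones.
\end{abstract}

\maketitle

\section{Introduction}

The Prague dimension, or product dimension, goes back to Ne\v{s}et\v{r}il, Pultr and R\"odl~\cite{NP,NR}.
For a graph $G$, it is the least number $\pdim(G)$ of complete graphs such that $G$ embeds in their direct product as an induced subgraph.
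It is often easier to work with $\idim(G)$, the least number of proper vertex colourings of $G$ such that any two non-adjacent vertices have the same colour in at least one of them.
By a result of Ne\v{s}et\v{r}il and R\"odl~\cite{NR}, the two parameters satisfy
\begin{align}\label{eq:pdim-idim}
\idim(G)\le \pdim(G)\le \idim(G)+1.
\end{align}

Improving a bound of Alon~\cite{Alon}, Eaton and R\"odl~\cite{ER} proved that an $n$-vertex graph of maximum degree $\Delta\ge1$ has Prague dimension $O(\Delta\log n)$; logarithms without a base are natural.
For the random graph $G_{n,p}$ with constant $p$, the order of magnitude was found by Guo, Patton and Warnke~\cite{GPW}.
Following work of Molnar, R\"odl, Sales and Schacht~\cite{MRSS}, Joos and Mattos~\cite{JM} showed that $\pdim(G_{n,p})=O(pn\log n/\log pn)$ with high probability in almost all of the sparse range.

Much less is known about a far simpler graph, the \emph{clique factor} $rK_s$, which consists of $r$ vertex-disjoint copies of $K_s$.
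For all $r,s\ge2$, we have
\begin{align}\label{eq:lower}
\idim(rK_s)\ge\max\{s,\log_2 r\}.
\end{align}
The first bound is immediate and the second is due to Lov\'asz, Ne\v{s}et\v{r}il and Pultr~\cite{LNP}; we recall both proofs in Section~\ref{sec:proofs}.
These authors showed in 1980 that $\pdim(rK_2)=(1+o(1))\log_2 r$, and they raised the problem of estimating $\pdim(rK_s)$ for larger $s$.
When $s$ is a prime power, orthogonal Latin squares give $\idim(rK_s)\le s\lceil \log r/\log s\rceil$.
This has the same shape as the bound of Joos and Mattos, and it is roughly the product of the two terms in~\eqref{eq:lower}.

Forty years later, Alon and Alweiss~\cite{AA} used the method of Gargano, K\"orner and Vaccaro~\cite{GKV} for Sperner capacities to prove that $\pdim(rK_s)=(1+o(1))\log_2r$ for every fixed~$s$.
They left open the asymptotic behaviour when $r$ and $s$ grow together.
Saxena, Velusamy and Weinberg~\cite{SVW} refined their method for $r=s^s$ and obtained the upper bound $s^{2-\Omega(1/\log\log s)}$, which is still nearly the square of the lower bound.
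Our first main result shows that~\eqref{eq:lower} is asymptotically tight, except possibly when its two terms are close to each other.

\begin{theorem}\label{thm:main}
Let $r,s\ge 2$ be integers\footnote{The $o(1)$ term tends to $0$ as $rs\to\infty$, uniformly over all admissible pairs $(r,s)$.} such that
\begin{align*}
\log_2 r\le s\, e^{-(\log s)^{6/7}} \qquad\text{or}\qquad \log_2 r\ge s\, e^{(\log s)^{6/7}}.
\end{align*}
Then,
\begin{align*}
\pdim(rK_s)=(1+o(1))\max\{s,\log_2 r\}.
\end{align*}
\end{theorem}

In particular, for every fixed $\eps>0$, the Prague dimension of $rK_s$ is $(1+o(1))s$ if $\log r\le s^{1-\eps}$, and it is $(1+o(1))\log_2r$ if $\log r\ge s^{1+\eps}$.
By~\eqref{eq:lower}, the exponent~$1$ is best possible in both statements.
The first one is perhaps the more surprising.
Indeed, $\idim(rK_s)=s$ is equivalent to the existence of $r-1$ mutually orthogonal Latin squares of order $s$, and so it forces $r\le s$.
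Allowing $o(s)$ further colourings raises the possible number of cliques to $\exp(s^{1-o(1)})$.

In the window excluded from Theorem~\ref{thm:main}, we do not determine the order of magnitude.
Our second main result gives the answer there up to a factor of $s^{o(1)}$.

\begin{theorem}\label{thm:all}
For all integers $r,s\ge2$, we have
\begin{align*}
\pdim(rK_s)\le e^{O(\sqrt{\log s})}\max\{s,\log_2 r\}.
\end{align*}
\end{theorem}

As in~\cite{AA}, we identify each clique with an abelian group and colour it by translations.
The task is then to find many short vectors over this group such that the difference of any two of them contains every group element as an entry.
The method of Gargano, K\"orner and Vaccaro produces two prescribed entries from the first and the last position in which two words differ.
We instead arrange the positions in a high-dimensional box and produce one prescribed entry from the extreme position in each of many directions.
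The directions are lattice points on a sphere, as in Behrend's construction~\cite{Behrend}.
This proves Theorem~\ref{thm:all}, and also Theorem~\ref{thm:main} for large $r$.

For small $r$, we can afford only about one coordinate for each group element.
We label the cliques by differential equations, and we associate a polynomial $A$ with almost every group element.
If $A$ does not solve the difference of two labels, then the element can be produced with almost no waste.
If it does, then one Taylor coefficient of $A$ can be read off from the equation, and so many group elements can share a coordinate.
This step is inspired by the power series method used by Kopparty~\cite{Kopparty} to list-decode multiplicity codes.
To make the saving large enough, we treat the Frobenius conjugates of each variable as independent variables.

Clique factors also arise in the theory of optimal stopping.
Suppose that the elements of a finite set carry independent non-negative weights with known distributions.
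A gambler sees the weights one at a time and must accept or reject each element on the spot, while keeping the accepted set independent in each of $q$ given matroids.
A prophet chooses such a set after seeing all the weights.
Let $\rho(q)$ be the supremum, over all instances, of the ratio between the optimal expected rewards of the prophet and the gambler.
Kleinberg and Weinberg~\cite{KW} proved that $\rho(q)\le 4q-2$, and a construction of theirs gives $\rho(q)=\Omega(\sqrt q)$.
Saxena, Velusamy and Weinberg~\cite{SVW} related this construction to the Prague dimension and deduced that $\rho(q)\ge q^{1/2+\Omega(1/\log\log q)}$.
Their reduction and Theorem~\ref{thm:all} together determine the exponent.

\begin{theorem}\label{thm:prophet}
We have $\rho(q)\ge q\,e^{-O(\sqrt{\log q})}$ as $q\to\infty$.
This holds even for partition matroids and identically distributed Bernoulli weights.
\end{theorem}

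The paper is organised as follows.
Section~\ref{sec:proofs} derives the three theorems from Lemma~\ref{lem:isolating} and from our main technical result, Theorem~\ref{thm:covering}.
Section~\ref{sec:ode} studies the differential equations that label the cliques.
We then prove Theorem~\ref{thm:covering} in Section~\ref{sec:covering} and Lemma~\ref{lem:isolating} in Section~\ref{sec:isolating}.

\section{Proofs of the main theorems}\label{sec:proofs}

We first recall why~\eqref{eq:lower} holds.
Let $\chi_1,\ldots,\chi_q$ be colourings as in the definition of $\idim(rK_s)$, with real numbers as colours.
In each colouring, a vertex shares its colour with at most one vertex of any other clique, so $q\ge s$.
Now pick distinct vertices $u_x,v_x$ in the $x$th clique.
The $r\times r$ matrix with entries $\prod_{i=1}^q(\chi_i(u_x)-\chi_i(v_y))$ is diagonal and non-singular.
Expanding the product shows that its rank is at most $2^q$, so $q\ge\log_2 r$.

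All our upper bounds use the following notion.
Let $V$ and $\Gamma$ be finite abelian groups.
A family $\Phi$ of homomorphisms from $V$ to $\Gamma$ is \emph{covering} if for every non-zero $z\in V$ and every $a\in\Gamma$, there is some $\varphi\in\Phi$ with $\varphi(z)=a$.
The next lemma is the reduction of Alon and Alweiss~\cite{AA}, in the form that we need.

\begin{lemma}\label{lem:reduction}
If $\Phi$ is a covering family from $V$ to $\Gamma$, then $\idim(rK_s)\le|\Phi|$ for all $2\le r\le |V|$ and $2\le s\le|\Gamma|$.
\end{lemma}

\begin{proof}
We view $rK_s$ as an induced subgraph of the graph on $V\times\Gamma$ whose components are the cliques $\{x\}\times\Gamma$.
For each $\varphi\in\Phi$, give the vertex $(x,u)$ the colour $u+\varphi(x)$. This colouring is proper.
Two vertices $(x,u)$ and $(y,v)$ with $x\ne y$ have the same colour when $\varphi(x-y)=v-u$, which holds for some $\varphi\in\Phi$.
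\end{proof}

Let $\Theta$ be a finite set and let $*$ be an additional symbol.
We call a matrix with entries in $\Theta\cup\{*\}$ \emph{$\Theta$-isolating} if for every non-empty set $Z$ of columns and every $\theta\in\Theta$, some row has the entry $\theta$ in one column of $Z$ and the entry $*$ in all other columns of $Z$.
Let $\iota(h,t)$ be the least number of rows of such a matrix with $h$ columns and $|\Theta|=t$.

\begin{lemma}\label{lem:isolating}
There is an absolute constant $C>0$ such that the following hold for integers $h\ge1$ and $t\ge2$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item We have $\iota(h,t)\le e^{C\sqrt{\log t}}\max\{h,t\}$.
\item If $h\to\infty$ and $h\ge t\,e^{(\log t)^{2/3}}$, then $\iota(h,t)\le(1+o(1))h$.
\end{enumerate}
\end{lemma}

The proof of Lemma~\ref{lem:isolating} is independent of the rest of the paper and is given in Section~\ref{sec:isolating}.
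From now on, $C$ denotes the constant in this lemma.
Isolating matrices give covering families directly.

\begin{lemma}\label{lem:linear}
Let $p$ be a prime and let $V$ and $\Gamma$ be vector spaces over $\F_p$ with $\dim V=h\ge1$ and $|\Gamma|=t\ge2$.
Then, there is a covering family from $V$ to $\Gamma$ of size at most $(p-1)\iota(h,t)$.
\end{lemma}

\begin{proof}
Identify $V$ with $\F_p^h$. Take a $\Gamma$-isolating matrix $M$ with $h$ columns and $\iota(h,t)$ rows, and replace each $*$ by $0$.
For every row $w$ and every $\lambda\in\F_p\setminus\{0\}$, take the map $z\mapsto\lambda\sum_{i}z_iM(w,i)$.
Given $z\ne0$ and $a\in\Gamma$, apply the isolating property to the support of~$z$.
It gives a row for which the sum equals $z_ia$ for some $i$ with $z_i\neq0$, and we choose $\lambda=z_i^{-1}$.
\end{proof}

When $h\le t$, these two lemmas give a family which is larger than $|\Gamma|$ by a factor of up to $p\,e^{C\sqrt{\log t}}$.
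The next theorem moves this factor into an error term.

\begin{theorem}\label{thm:covering}
Let $m,L,k$ be positive integers and let $p$ be a prime with $4m^2\le p\le 2^k$. Set
\begin{align*}
K\coloneqq\left\lfloor \frac{p}{2m^2}\right\rfloor\qquad\text{and}\qquad t\coloneqq p^{L(m+k+2)}.
\end{align*}
Then, there are abelian groups $V$ and $\Gamma$ with $\log_2|V|\ge K^{mL}$ and $|\Gamma|=t$, and a covering family $\Phi$ from $V$ to $\Gamma$, such that
\begin{align*}
|\Phi|\le\left(\Big(1+\frac1p\Big)^{Lk}+2mLp\cdot 2^{-L}e^{C\sqrt{\log t}}\right)t.
\end{align*}
\end{theorem}

We also use that for all sufficiently large $y$, the interval $[y,\,y+y/(\log y)^6]$ contains a prime.
This follows from the prime number theorem with its classical error term, see~\cite[Chapter~18]{Davenport}.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:all}, assuming Lemma~\ref{lem:isolating} and Theorem~\ref{thm:covering}]
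By~\eqref{eq:pdim-idim} and~\eqref{eq:lower}, we only need upper bounds on $\idim(rK_s)$.
Lemmas~\ref{lem:reduction} and~\ref{lem:linear} with $p=2$ give
\begin{align}\label{eq:binary}
\idim(rK_s)\le\iota\big(\lceil\log_2r\rceil,\,2^{\lceil\log_2s\rceil}\big).
\end{align}
As $2^{\lceil\log_2s\rceil}<2s$, Theorem~\ref{thm:all} follows from Lemma~\ref{lem:isolating}(i).
If $\log_2r\ge s\,e^{(\log s)^{6/7}}$ and $rs$ is sufficiently large, then Lemma~\ref{lem:isolating}(ii) applies to~\eqref{eq:binary} and gives $\idim(rK_s)\le(1+o(1))\log_2r$.

It remains to prove Theorem~\ref{thm:main} when $\log_2r\le s\,e^{-(\log s)^{6/7}}$. In this case $s\to\infty$.
We set $u\coloneqq(\log s)^{1/20}$ and
\begin{align*}
L\coloneqq\lceil u^{11}\rceil,\qquad m\coloneqq\lceil u^{6}\rceil,\qquad k\coloneqq\lceil 2u^{3}\rceil,\qquad D\coloneqq L(m+k+2).
\end{align*}
Then $D=(1+o(1))u^{17}$, and so $\log (s^{1/D})=(1+o(1))u^3$.
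Hence there is a prime $p$ with
\begin{align*}
s^{1/D}\le p\le\big(1+O(u^{-18})\big)s^{1/D}.
\end{align*}
It satisfies $4m^2\le p\le2^k$ for large $s$, because $\log p=(1+o(1))u^3$ and $2\log 2>1$.
Moreover, $t=p^D$ satisfies $s\le t\le(1+O(u^{-1}))s$.

Let $V$, $\Gamma$ and $\Phi$ be given by Theorem~\ref{thm:covering}.
We have $Lk/p=o(1)$ and
\begin{align*}
2mLp\cdot2^{-L}e^{C\sqrt{\log t}}\le\exp\big(O(u^{10})-u^{11}\log2\big)=o(1),
\end{align*}
so $|\Phi|\le(1+o(1))s$.
Finally, $K\ge p/(4m^2)$ implies that
\begin{align*}
\log\big(K^{mL}\big)\ge\log t-L(k+2)\log p-mL\log(4m^2)\ge\log s-O(u^{17}\log u).
\end{align*}
Since $17/20<6/7$, we obtain $\log_2|V|\ge K^{mL}\ge\log_2r$ for large $s$.
Lemma~\ref{lem:reduction} now gives $\idim(rK_s)\le(1+o(1))s$.
\end{proof}

For Theorem~\ref{thm:prophet}, we use the instance from~\cite{KW,SVW}.

\begin{proof}[Proof of Theorem~\ref{thm:prophet}, assuming Theorem~\ref{thm:all}]
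Let $s\coloneqq\lfloor q\,e^{-C'\sqrt{\log q}}\rfloor$ and $r\coloneqq s^s$, where $C'$ is a large constant.
For large $q$, Theorem~\ref{thm:all} gives
\begin{align*}
\idim(rK_s)\le e^{O(\sqrt{\log s})}s\log_2s\le q.
\end{align*}
Take $q$ colourings which witness this, with repetitions if necessary.
Each of them defines a partition matroid on the vertex set of $rK_s$, in which a set is independent if its elements have distinct colours.
A set is independent in all $q$ matroids if and only if it is contained in one of the $r$ cliques.

Independently, give each vertex weight $1$ with probability $1/s$, and weight $0$ otherwise.
With probability $1-(1-s^{-s})^{r}\ge1-1/e$, some clique has total weight $s$.
So the expected reward of the prophet is at least $(1-1/e)s$.
The gambler gains at most $1$ from the first accepted vertex, and is then confined to the unrevealed vertices of its clique.
Their expected total weight is less than $1$.
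Therefore, $\rho(q)\ge(1-1/e)s/2$.
\end{proof}

\section{Differential equations over a finite field}\label{sec:ode}

In this section, we define the group $V$ in Theorem~\ref{thm:covering}. Its elements are differential equations, and we show how to recover a Taylor coefficient of a solution from additive functions of the equation.

Let $m,L,k,p$ and $K$ be as in Theorem~\ref{thm:covering}. Note that $m<p$ and $2\le K<p$.
Let $\F$ be the field with $N\coloneqq p^L$ elements, and let $\sigma(x)\coloneqq x^p$ be its Frobenius automorphism.
We work with three vector spaces over $\F$.
\begin{itemize}
\item $\A$ consists of the polynomials in one variable $X$ of degree at most $m$.
\item $V$ consists of the polynomials in the variables $Y_{j,e}$, where $0\le j<m$ and $0\le e<L$, which have degree less than $K$ in each variable.
\item $W$ consists of the polynomials in the variables $X_0,\ldots,X_{L-1}$ which have degree less than $m^2K$ in each variable.
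\end{itemize}
As $m^2K\le p/2$, we have
\begin{align}\label{eq:dimensions}
\dim_\F\A=m+1,\qquad \dim_\F V=K^{mL}\qquad\text{and}\qquad\dim_\F W\le 2^{-L}N.
\end{align}

For $A\in\A$, let $A^{(j)}$ be its $j$th formal derivative.
For $0\le j\le m$ and $0\le e<L$, let $A_{j,e}\in\F[X_e]$ be obtained from $A^{(j)}$ by applying $\sigma^e$ to each coefficient and renaming the variable $X_e$.
For $x\in\F$, we write $\hat x\coloneqq(x,\sigma(x),\ldots,\sigma^{L-1}(x))$. Then,
\begin{align}\label{eq:conjugates}
A_{j,e}(\hat x)=\sigma^e\big(A^{(j)}(x)\big)\qquad\text{and, for $j<m$,}\qquad\frac{\partial A_{j,e}}{\partial X_e}=A_{j+1,e}.
\end{align}

For $f\in V$, let $f[A]$ be the polynomial obtained by substituting $A_{j,e}$ for each variable $Y_{j,e}$.
Its degree in each $X_e$ is at most $m^2(K-1)$, so $f\mapsto f[A]$ is a linear map from $V$ to $W$.
We think of $f[A]=0$ as saying that $A$ solves the differential equation $f$.
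Our first lemma shows that a small proportion of the points $\hat x$ suffices to test whether an element of $W$ is zero.

\begin{lemma}\label{lem:hitting}
There is a set $S\subseteq\F$ with $|S|\le2^{-L}N$ such that every non-zero $g\in W$ satisfies $g(\hat x)\ne0$ for some $x\in S$.
\end{lemma}

\begin{proof}
The substitution $X_e\mapsto X^{p^e}$ sends distinct monomials of $W$ to distinct powers of $X$ with exponents less than $N$, because expansions in base $p$ are unique.
So it sends a non-zero $g\in W$ to a non-zero polynomial of degree less than $N$, and hence $g(\hat x)\ne0$ for some $x\in\F$.
It follows that the functionals $g\mapsto g(\hat x)$ span the dual space of $W$.
Choose a basis among them and let $S$ be the corresponding set of points. The bound on $|S|$ follows from~\eqref{eq:dimensions}.
\end{proof}

We fix such a set $S$.
We order the variables $Y_{j,e}$ lexicographically by $(j,e)$, and we write $\partial_{j,e}$ for the partial derivative with respect to $Y_{j,e}$.
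A \emph{probe} is a tuple
\begin{align*}
\pi=(j,e,\mu,x,c_0,\ldots,c_j)
\end{align*}
with integers $0\le j<m$, $0\le e<L$ and $1\le\mu<K$, a point $x\in S$, and $c_0,\ldots,c_j\in\F$.
We call $j$ the \emph{order} of $\pi$. By Lemma~\ref{lem:hitting}, the number of probes of order $j$ is at most
\begin{align}\label{eq:probes}
Lp\cdot2^{-L}N^{j+2}.
\end{align}

Fix a probe $\pi$, and let $\M_\pi$ be the set of monomials of $V$ which involve only variables after $Y_{j,e}$, including the monomial $1$. Then,
\begin{align}\label{eq:monomials}
|\M_\pi|\le K^{(m-j)L}\le N^{m-j}.
\end{align}
Every $f\in V$ can be written uniquely as $f=\sum_{\nu\in\M_\pi}f_\nu\,\nu$, where each $f_\nu$ involves only the variables up to and including $Y_{j,e}$.
For a polynomial $g$ in these variables, let $g(\hat c)$ be its value when each $Y_{i,e'}$ is set to $\sigma^{e'}(c_i)$.
For $0\le i\le j$ and $\nu\in\M_\pi$, we set
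\begin{align*}
u_{i,\nu}(f)\coloneqq\sigma^{-e}\Big(\big(\partial_{i,e}\,\partial_{j,e}^{\,\mu-1}f_\nu\big)(\hat c)\Big),
\end{align*}
and we define
\begin{align}\label{eq:gamma-beta}
\gamma_{\pi,\nu}(f)\coloneqq u_{j,\nu}(f)\qquad\text{and}\qquad\beta_{\pi,\nu}(f)\coloneqq-\sum_{i=0}^{j-1}c_{i+1}u_{i,\nu}(f).
\end{align}
As $\sigma$ is additive, $\gamma_{\pi,\nu}$ and $\beta_{\pi,\nu}$ are additive maps from $V$ to $\F$. They depend only on $\pi$ and~$\nu$.

A probe of order $j$ records the derivatives of a solution at $x$ up to order $j$.
The next lemma says that a suitable probe recovers the derivative of order $j+1$ from the equation.

\begin{lemma}\label{lem:probe}
Let $f\in V$ be non-zero and let $A\in\A$ satisfy $f[A]=0$.
Then, there is a probe $\pi=(j,e,\mu,x,c_0,\ldots,c_j)$ such that
\begin{enumerate}[label=\normalfont(\roman*)]
\item $c_i=A^{(i)}(x)$ for all $0\le i\le j$;
\item $\gamma_{\pi,\nu}(f)\ne0$ for some $\nu\in\M_\pi$;
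\item $\beta_{\pi,\nu}(f)=A^{(j+1)}(x)\,\gamma_{\pi,\nu}(f)$ for all $\nu\in\M_\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Carry out the substitutions which turn $f$ into $f[A]$ one at a time, in the order of the variables.
Let $Y_{j,e}$ be the first variable after whose substitution the polynomial is zero, and write $f=\sum_\nu f_\nu\,\nu$ as above.
Then $f_\nu[A]=0$ for every $\nu$.

On the other hand, some $f_\nu$ is still non-zero when only the variables before $Y_{j,e}$ have been substituted.
At that stage it is a polynomial in $Y_{j,e}$ of degree less than $K<p$, with coefficients in $\F[X_0,\ldots,X_{L-1}]$.
By Taylor's formula, one of its derivatives of order less than $K$ does not vanish at $Y_{j,e}=A_{j,e}$.
Let $\mu$ be the least integer such that $(\partial_{j,e}^{\,\mu}f_\nu)[A]\ne0$ for some $\nu$.
We have shown that $1\le\mu<K$.
Set $g_\nu\coloneqq\partial_{j,e}^{\,\mu-1}f_\nu$. By the minimality of $\mu$,
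\begin{align}\label{eq:vanishing}
g_\nu[A]=0\qquad\text{for every }\nu.
\end{align}

By the choice of $\mu$ and Lemma~\ref{lem:hitting}, there is a point $x\in S$ such that $(\partial_{j,e}g_\nu)[A]$ does not vanish at $\hat x$ for some $\nu$.
We complete the probe by setting $c_i\coloneqq A^{(i)}(x)$ for $0\le i\le j$, so that (i) holds.
By~\eqref{eq:conjugates}, we have
\begin{align}\label{eq:evaluation}
(\partial_{i,e}g_\nu)[A](\hat x)=(\partial_{i,e}g_\nu)(\hat c)=\sigma^e\big(u_{i,\nu}(f)\big)
\end{align}
for all $0\le i\le j$ and all $\nu$. The case $i=j$ gives (ii).

To prove (iii), we differentiate the polynomial identity~\eqref{eq:vanishing} with respect to $X_e$.
Among the polynomials substituted into $g_\nu$, only $A_{0,e},\ldots,A_{j,e}$ can involve $X_e$.
Thus, the chain rule and~\eqref{eq:conjugates} give
\begin{align*}
\sum_{i=0}^{j}(\partial_{i,e}g_\nu)[A]\cdot A_{i+1,e}=0.
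\end{align*}
We evaluate this at $\hat x$ and apply $\sigma^{-e}$. By~\eqref{eq:conjugates} and~\eqref{eq:evaluation}, we obtain
\begin{align*}
\sum_{i=0}^{j}u_{i,\nu}(f)\,A^{(i+1)}(x)=0.
\end{align*}
In view of (i) and~\eqref{eq:gamma-beta}, this is (iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:covering}}\label{sec:covering}

We keep the notation of Section~\ref{sec:ode}.
Lemma~\ref{lem:probe} will deal with the case $f[A]=0$.
When $f[A]\ne0$, we apply the next lemma to $f[A]$.
It handles only spaces of small dimension, but $W$ is small enough.

\begin{lemma}\label{lem:multilinear}
Let $n$ be a positive integer and let $U$ be a vector space over $\F_p$ of dimension at most $2^n$.
Then, there is a family of at most $(p+1)^n$ linear maps from $U$ to $\F_p\times\F_p^n$ with the following property.
For every non-zero $z\in U$ and every $b\in\F_p^n$, one of the maps sends $z$ to $(\gamma,\gamma b)$ for some $\gamma\in\F_p\setminus\{0\}$.
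\end{lemma}

\begin{proof}
We may assume that $U$ is the space of multilinear polynomials in variables $T_1,\ldots,T_n$ over $\F_p$.
For each $1\le i\le n$, we define $p+1$ linear operators on $U$.
Write $z=z_0+T_iz_1$, where $z_0$ and $z_1$ do not involve $T_i$, and set
\begin{align*}
P_{i,c}\,z\coloneqq(1+cT_i)(z_0+cz_1)\quad\text{for }c\in\F_p,\qquad\text{and}\qquad P_{i,\infty}\,z\coloneqq z_1-T_iz_0.
\end{align*}

Let $z\ne0$ and $b\in\F_p^n$.
We claim that one of these operators sends $z$ to $(1+b_iT_i)z'$, where $z'$ is non-zero and involves only variables of $z$ other than $T_i$.
If $z_0+b_iz_1\ne0$, then $P_{i,b_i}$ does so.
Otherwise, $z_0=-b_iz_1$ and $z_1\ne0$, and so $P_{i,\infty}\,z=(1+b_iT_i)z_1$.

Factors which do not involve $T_i$ can be pulled out of $P_{i,c}$.
Applying the claim for $i=1,\ldots,n$ in turn, we find that one of the $(p+1)^n$ compositions $P_{n,c_n}\cdots P_{1,c_1}$ sends $z$ to $\gamma\prod_{i=1}^n(1+b_iT_i)$ with $\gamma\in\F_p\setminus\{0\}$.
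To obtain the family, follow each composition by the map which records the constant term and the coefficients of $T_1,\ldots,T_n$.
\end{proof}

We can now construct the covering family.

\begin{proof}[Proof of Theorem~\ref{thm:covering}]
Let $V$ be as in Section~\ref{sec:ode}, and set
\begin{align*}
\Gamma\coloneqq\F\times\A\times\F^k\qquad\text{and}\qquad B\coloneqq e^{C\sqrt{\log t}}.
\end{align*}
By~\eqref{eq:dimensions}, we have $\log_2|V|\ge K^{mL}$ and $|\Gamma|=N^{m+k+2}=t$.
The group $\Gamma$ is a vector space over $\F$, and each of its elements with non-zero first coordinate has the form
\begin{align}\label{eq:target}
a\cdot(1,A,b),\qquad\text{where } a\in\F\setminus\{0\},\ A\in\A\text{ and }b\in\F^k.
\end{align}
We construct three families $\Phi_1,\Phi_2,\Phi_3$ of additive maps from $V$ to $\Gamma$.
Given a non-zero $f\in V$, the first one reaches the elements~\eqref{eq:target} with $f[A]\ne0$, and the second one reaches those with $f[A]=0$.
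The third one reaches the elements with first coordinate zero.

\medskip
\noindent\emph{The first family.}
By~\eqref{eq:dimensions}, the dimension of $W$ over $\F_p$ is at most $L2^{-L}N\le N\le2^{Lk}$.
We identify $\F^k$ with $\F_p^{Lk}$ and apply Lemma~\ref{lem:multilinear} with $U=W$ and $n=Lk$.
This gives at most $(p+1)^{Lk}$ additive maps $(\gamma,\beta)\colon W\to\F_p\times\F^k$.
For each of them, each $A\in\A$ and each $\lambda\in\F\setminus\{0\}$, we put the map
\begin{align*}
f\mapsto\lambda\cdot\big(\gamma(f[A]),\ \gamma(f[A])\,A,\ \beta(f[A])\big)
\end{align*}
into $\Phi_1$. Thus,
\begin{align}\label{eq:phi1}
|\Phi_1|\le(p+1)^{Lk}N^{m+2}=\Big(1+\frac1p\Big)^{Lk}t.
\end{align}
Consider an element~\eqref{eq:target} with $f[A]\ne0$.
One of the maps $(\gamma,\beta)$ satisfies $\gamma(f[A])\ne0$ and $\beta(f[A])=\gamma(f[A])\,b$.
With $\lambda=a/\gamma(f[A])$, the corresponding member of $\Phi_1$ sends $f$ to $a\cdot(1,A,b)$.

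\medskip
\noindent\emph{The second family.}
Let $\pi=(j,e,\mu,x,c_0,\ldots,c_j)$ be a probe. As $j+1\le m<p$, we may define
\begin{align*}
A_\pi\coloneqq\sum_{i=0}^{j}\frac{c_i}{i!}(X-x)^i\in\A\qquad\text{and}\qquad E_\pi\coloneqq\frac{(X-x)^{j+1}}{(j+1)!}\in\A.
\end{align*}
Let $\Theta_\pi$ be the set of pairs $(R,b)\in\A\times\F^k$ such that $(X-x)^{j+2}$ divides $R$.
By~\eqref{eq:monomials} and $k\ge1$, we have
\begin{align*}
|\M_\pi|\le|\Theta_\pi|=N^{m-j-1+k}\le t.
\end{align*}
Hence Lemma~\ref{lem:isolating}(i) gives a $\Theta_\pi$-isolating matrix $M_\pi$ with columns indexed by $\M_\pi$ and with at most $BN^{m-j-1+k}$ rows.

For $\theta=(R,b)\in\Theta_\pi$, define a linear map $\psi_\theta\colon\F^2\to\Gamma$ by
\begin{align*}
\psi_\theta(\gamma,\beta)\coloneqq\big(\gamma,\ \gamma(A_\pi+R)+\beta E_\pi,\ \gamma b\big),
\end{align*}
and let $\psi_*$ be the zero map.
For each probe $\pi$, each row $w$ of $M_\pi$ and each $\lambda\in\F\setminus\{0\}$, we put the additive map
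\begin{align}\label{eq:second-map}
f\mapsto\lambda\sum_{\nu\in\M_\pi}\psi_{M_\pi(w,\nu)}\big(\gamma_{\pi,\nu}(f),\,\beta_{\pi,\nu}(f)\big)
\end{align}
into $\Phi_2$. It follows from~\eqref{eq:probes} that
\begin{align}\label{eq:phi2}
|\Phi_2|\le\sum_{j=0}^{m-1}\big(Lp\cdot2^{-L}N^{j+2}\big)\cdot BN^{m-j-1+k}\cdot N=mLp\cdot2^{-L}Bt.
\end{align}

Now let $f\ne0$ and consider an element~\eqref{eq:target} with $f[A]=0$.
Let $\pi$ be the probe given by Lemma~\ref{lem:probe}.
By part (i) of that lemma and Taylor's formula, we have
\begin{align*}
A=A_\pi+A^{(j+1)}(x)E_\pi+R
\end{align*}
for some $R\in\A$ divisible by $(X-x)^{j+2}$. Set $\theta\coloneqq(R,b)\in\Theta_\pi$.
By part (iii), every $\nu\in\M_\pi$ satisfies
\begin{align}\label{eq:right-value}
\psi_\theta\big(\gamma_{\pi,\nu}(f),\,\beta_{\pi,\nu}(f)\big)=\gamma_{\pi,\nu}(f)\cdot(1,A,b).
\end{align}

Let $Z\coloneqq\{\nu\in\M_\pi:\gamma_{\pi,\nu}(f)\ne0\}$, which is non-empty by part (ii).
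If $\nu\notin Z$, then part (iii) gives $\beta_{\pi,\nu}(f)=0$ as well, so $\nu$ contributes nothing to~\eqref{eq:second-map}.
Since $M_\pi$ is isolating, some row $w$ has the entry $\theta$ in one column $\nu_0\in Z$ and the entry $*$ in all other columns of $Z$.
By~\eqref{eq:right-value}, the sum in~\eqref{eq:second-map} for this row equals $\gamma_{\pi,\nu_0}(f)\cdot(1,A,b)$.
With $\lambda=a/\gamma_{\pi,\nu_0}(f)$, the corresponding member of $\Phi_2$ sends $f$ to $a\cdot(1,A,b)$.

\medskip
\noindent\emph{The third family.}
The subspace $\Gamma_0\coloneqq\{0\}\times\A\times\F^k$ has $t/N$ elements.
The dimension of $V$ over $\F_p$ is $LK^{mL}\le L(p/2)^{mL}\le N^m\le t/N$.
By Lemmas~\ref{lem:isolating}(i) and~\ref{lem:linear}, there is a covering family $\Phi_3$ from $V$ to $\Gamma_0$ with
\begin{align}\label{eq:phi3}
|\Phi_3|\le pB\,\frac tN\le p\cdot2^{-L}Bt.
\end{align}

The union $\Phi\coloneqq\Phi_1\cup\Phi_2\cup\Phi_3$ is a covering family from $V$ to $\Gamma$.
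The bound on its size follows from~\eqref{eq:phi1},~\eqref{eq:phi2} and~\eqref{eq:phi3}.
\end{proof}

\section{Proof of Lemma~\ref{lem:isolating}}\label{sec:isolating}

It remains to construct isolating matrices.
We use Behrend's observation~\cite{Behrend} that a large part of a high-dimensional grid lies on a single sphere.

\begin{proof}[Proof of Lemma~\ref{lem:isolating}]
Set
\begin{align*}
d\coloneqq\big\lceil\sqrt{\log t}\,\big\rceil+2,\qquad R\coloneqq\big\lceil(dt)^{1/(d-2)}\big\rceil\qquad\text{and}\qquad H\coloneqq\big\lceil h^{1/d}\big\rceil.
\end{align*}
The squared Euclidean norm takes at most $dR^2$ values on $\{0,\ldots,R-1\}^d$, and $R^d/(dR^2)\ge t$.
So, given a set $\Theta$ of size $t$, we can choose distinct points $v_\theta$ of this grid, one for each $\theta\in\Theta$, which all have the same norm.
They satisfy
\begin{align}\label{eq:sphere}
\langle v_{\theta'},v_\theta\rangle<\langle v_\theta,v_\theta\rangle\qquad\text{for all }\theta'\ne\theta.
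\end{align}

We index the columns of a matrix by $h$ distinct points of $\{0,\ldots,H-1\}^d$ and its rows by all points of $\{0,\ldots,H+R-2\}^d$.
The entry in row $w$ and column $z$ is $\theta$ if $w-z=v_\theta$, and it is $*$ if there is no such $\theta$.

To see that this matrix is $\Theta$-isolating, let $Z$ be a non-empty set of columns and let $\theta\in\Theta$.
Choose $z\in Z$ with $\langle z,v_\theta\rangle$ as large as possible.
The row $w=z+v_\theta$ has the entry $\theta$ in column $z$.
Suppose that it has an entry $\theta'\in\Theta$ in another column $z'\in Z$.
Then $z'+v_{\theta'}=z+v_\theta$ and $\theta'\ne\theta$.
By~\eqref{eq:sphere}, this gives $\langle z',v_\theta\rangle>\langle z,v_\theta\rangle$, which contradicts the choice of $z$.

We now count the rows. Since $d\ge3$ and $\log t\le(d-2)^2$, we have
\begin{align*}
R\le2\,d^{1/(d-2)}\,t^{2/(d(d-2))}\,t^{1/d}\le6e^2\,t^{1/d}\le45\,t^{1/d}.
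\end{align*}
Therefore,
\begin{align}\label{eq:rows}
\iota(h,t)\le(H+R-1)^d\le\big(h^{1/d}+45\,t^{1/d}\big)^d.
\end{align}
The right-hand side is at most $46^d\max\{h,t\}$. As $d=O(\sqrt{\log t})$, this proves (i).

For (ii), note that~\eqref{eq:rows} also gives
\begin{align*}
\iota(h,t)\le h\exp\big(45\,d\,(t/h)^{1/d}\big).
\end{align*}
By passing to subsequences, we may assume that $t$ is bounded or that $t\to\infty$.
In the first case, $d\,(t/h)^{1/d}=o(1)$ because $h\to\infty$.
In the second case, the assumption on $h$ gives
\begin{align*}
d\,(t/h)^{1/d}\le d\exp\big(-(\log t)^{2/3}/d\big)=d\exp\big(-\Omega(d^{1/3})\big)=o(1).
\end{align*}
This proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alon}
N.~Alon, \emph{Covering graphs by the minimum number of equivalence relations}, Combinatorica \textbf{6} (1986), 201--206.

\bibitem{AA}
N.~Alon and R.~Alweiss, \emph{On the product dimension of clique factors}, European J. Combin. \textbf{86} (2020); arXiv:1905.10483.

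\bibitem{Behrend}
F.~A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. \textbf{32} (1946), 331--332.

\bibitem{Davenport}
H.~Davenport, \emph{Multiplicative number theory}, third ed., Graduate Texts in Mathematics 74, Springer, 2000.

\bibitem{ER}
N.~Eaton and V.~R\"odl, \emph{Graphs of small dimensions}, Combinatorica \textbf{16} (1996), 59--85.

\bibitem{GKV}
L.~Gargano, J.~K\"orner and U.~Vaccaro, \emph{Sperner capacities}, Graphs Combin. \textbf{9} (1993), 31--46.

\bibitem{GPW}
H.~Guo, K.~Patton and L.~Warnke, \emph{Prague dimension of random graphs}, Combinatorica \textbf{43} (2023); arXiv:2011.09459.

\bibitem{JM}
F.~Joos and L.~Mattos, \emph{On the Prague dimension of sparse random graphs}, arXiv:2512.08899 (2025).

\bibitem{KW}
R.~Kleinberg and S.~M. Weinberg, \emph{Matroid prophet inequalities}, Proceedings of the 44th ACM Symposium on Theory of Computing (2012), 123--136.

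\bibitem{Kopparty}
S.~Kopparty, \emph{List-decoding multiplicity codes}, Theory Comput. \textbf{11} (2015), 149--182.

\bibitem{LNP}
L.~Lov\'asz, J.~Ne\v{s}et\v{r}il and A.~Pultr, \emph{On a product dimension of graphs}, J. Combin. Theory Ser. B \textbf{29} (1980), 47--67.

\bibitem{MRSS}
A.~Molnar, V.~R\"odl, M.~Sales and M.~Schacht, \emph{Representation and dimension of sparse random graphs}, preprint.

\bibitem{NP}
J.~Ne\v{s}et\v{r}il and A.~Pultr, \emph{A Dushnik--Miller type dimension of graphs and its complexity}, Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. 56, Springer, 1977, 482--493.

\bibitem{NR}
J.~Ne\v{s}et\v{r}il and V.~R\"odl, \emph{A simple proof of the Galvin--Ramsey property of the class of all finite graphs and a dimension of a graph}, Discrete Math. \textbf{23} (1978), 49--55.

\bibitem{SVW}
R.~R. Saxena, S.~Velusamy and S.~M. Weinberg, \emph{An improved lower bound for matroid intersection prophet inequalities}, 14th Innovations in Theoretical Computer Science Conference (2023); arXiv:2209.05614.

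\end{thebibliography}

\end{document}
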